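\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\sS}{{\mathbb S}}
\newcommand{\CalA}{\mathcal{A}}
\newcommand{\CalB}{\mathcal{B}}
\newcommand{\CalD}{\mathcal{D}}
\newcommand{\CalG}{\mathcal{G}}
\newcommand{\CalX}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Delone dynamical systems and the HK conjecture]{Delone dynamical systems with prescribed cohomology and the HK conjecture for $\ZZ^d$-actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Matui's HK conjecture holds for all free minimal $\ZZ^d$-actions on the Cantor set if and only if $d\le 3$. Localized at a prime $p$, it holds if and only if $d<2p$. The counterexamples are uniquely ergodic Delone dynamical systems of finite type, obtained from a construction that puts any finite complex of dimension at most $d$ into the cohomology of a substitution hull. It follows that neither the homology nor the algebra of tight binding operators determines the other. We also disprove the conjecture for the fundamental group of every closed smooth aspherical manifold of dimension at least four, provided this group is exact.
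\end{abstract}

\maketitle

\section*{Introduction}

The hamiltonians of a solid come in families, indexed by a compact space on which the translations act. For a crystal this space is a torus. For a quasicrystal it is a Delone dynamical system $\Omega$, locally the product of a ball and a Cantor set. Two kinds of invariants are attached to $\Omega$. Its cohomology is built from patterns and can often be calculated. The $K$-theory of its algebra of tight binding operators contains the classes of spectral projections and is the one that matters for the electrons. For a torus the two agree, and much of the topological theory of quasicrystals depends on passing from one to the other.

Do they always agree? In dimensions $d\le3$ the answer is known to be yes. For general $d$ the question is the case of free minimal $\ZZ^d$-actions of what is now called the HK conjecture.

This paper answers the question. The conjecture fails for every $d\ge4$, already for primitive substitutions. It holds with coefficients in a ring $\Lambda\subset\QQ$ exactly when all primes $p\le d/2$ are invertible in $\Lambda$ (Theorem \ref{main}). The spectral sequence leading from cohomology to $K$-theory degenerates for all systems exactly when $d\le5$ (Theorem \ref{degenerate}). No other formula in terms of the homology groups can replace the conjecture, since there are systems with equal homology and different $K$-theory. There are also systems with different homology whose tight binding operators have the same spectra and the same integrated densities of states (Theorem \ref{hear}). Finally, the failure occurs for the fundamental group of any closed smooth aspherical manifold of dimension at least four, as long as the group is exact (Theorem \ref{general}). This includes all torsion-free polycyclic groups of Hirsch length at least four.

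Let us describe the earlier work. An isomorphism between $K$-theory and cohomology for all $d$ was stated by Forrest and Hunton \cite{FH}. Their argument relied on absence of torsion, but torsion does occur, see \cite{GHK,M1}. What remained was a rational isomorphism and a spectral sequence \cite{SB,PY}. Matui \cite{M2} formulated the HK conjecture for minimal, essentially principal \'etale groupoids over the Cantor set. It holds for principal groupoids of dynamic asymptotic dimension at most two \cite{BDGW}. Scarparo \cite{Sc} disproved it by a non-free action of the infinite dihedral group. Closest to our results is Deeley's free counterexample \cite{D}, whose dimension was later lowered to four by Chaiser \cite{Ch}. These are odometers of particular non-abelian Bieberbach groups. The torsion responsible for the failure comes from the acting group, so this method gives nothing for $\ZZ^d$. For tilings, Liu, Rosenberg and Trevi\~no \cite{LRT} have studied the Chern character by computing cup products; see also Matui's recent paper \cite{M3}. We know of no earlier counterexample for an abelian group.

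We state our results for $\ZZ^d$ in the setting of Lenz and Stollmann \cite{LS1}. One starts from a compact invariant set of Delone sets and lets it produce the operator algebra and its trace. For the counterexamples we decide which algebra we want and build the parameter space accordingly. The sites of $\ZZ^d$ are labelled by vertices of a simplicial complex $Y$ in such a way that neighbouring labels span a simplex. The space of these labellings remembers $Y$. It is then made minimal by inserting every pattern again and again, and we show that this can be done without losing $Y$.

\section{Generalities on Delone dynamical systems and their invariants}

In this section we fix notation, state the conjecture and record the part of it that holds for reasons of dimension.

\medskip

As in \cite{LS1}, a {\it Delone dynamical system of finite type} (DDSF) is a translation invariant set $\Omega$ of Delone sets in $\RR^d$, compact in the natural topology, with finitely many ball patterns of each radius. Its {\it tight binding algebra} $\CalA(\Omega)$ is the norm completion of the families $(A_\omega)_{\omega\in\Omega}$ of finite range operators on $\ell^2(\omega)$ whose matrix elements depend only on a surrounding pattern of bounded size. If $\Omega$ is minimal and $A\in\CalA(\Omega)$ is selfadjoint, every $A_\omega$ has the spectrum of $A$. If $\Omega$ is uniquely ergodic, the density of states of $A_\omega$ is the measure $\varphi\mapsto\tau(\varphi(A))$, where $\tau$ is the trace per unit volume. See \cite[Section 4]{LS1} and \cite{LS2} for these two facts.

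Let $M$ be a closed smooth aspherical manifold of dimension $d$, with universal cover $\widetilde M$ and fundamental group $\Gamma$. Until Section 5 we only need $M=\TT^d$, $\Gamma=\ZZ^d$. An action of $\Gamma$ on a compact, metrizable, totally disconnected space $X$ has the {\it suspension} $\Omega(X)=(X\times\widetilde M)/\Gamma$, a compact space of dimension $d$. The groupoid $\CalG=X\rtimes\Gamma$ has homology $H_k(\CalG)=H_k(\Gamma;C(X,\ZZ))$.

\begin{definition}
Let $\Lambda$ be a subring of $\QQ$. The action {\rm satisfies HK over $\Lambda$} if there are isomorphisms of abelian groups
$$K_i(C(X)\rtimes_r\Gamma)\otimes\Lambda\cong\bigoplus_{k\ge0}H_{2k+i}(\CalG)\otimes\Lambda,\qquad i=0,1.$$
For $\Lambda=\ZZ$ we just say that it {\rm satisfies HK}.
\end{definition}

No naturality is required here, so a counterexample has to exclude every abstract isomorphism.

Cohomology of compact spaces is \v Cech cohomology, with integer coefficients unless others are indicated. We have $H^j(\Omega(X);A)=H^j(\Gamma;C(X,A))$. If the action is amenable and the pullback of the tangent bundle $TM$ to $\Omega(X)$ has a spin structure, then
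\begin{equation}\label{duality}
H_k(\CalG)\cong H^{d-k}(\Omega(X)),\qquad K_i(C(X)\rtimes_r\Gamma)\cong K^{d-i}(\Omega(X)).
\end{equation}
The first isomorphism is Poincar\'e duality. For $\ZZ^d$ the second is Connes' Thom isomorphism \cite{C}, and it is natural in $X$. In general it combines the Baum--Connes theorem for amenable groupoids \cite{Tu} with Kasparov's Poincar\'e duality \cite{Kas}.

\begin{remark}\label{encode}{\rm
Subshifts give Delone sets. Let $X$ be a $\ZZ^d$-subshift such that every letter occurs in every $\xi\in X$. Choose an injection $\iota$ of the alphabet into $[0,\frac14]$ and put $\omega(\xi)=\{z+\iota(\xi(z))e_1:z\in\ZZ^d\}$. The image of $\omega(\xi)-x$ in $\TT^d$ determines $x$ modulo $\ZZ^d$. Hence $[\xi,x]\mapsto\omega(\xi)-x$ identifies $\Omega(X)$ with a DDSF of density one. Its finite range operators are the finite sums of shifts multiplied by locally constant functions. Thus $\CalA(\Omega(X))=C(X)\rtimes\ZZ^d$.}
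\end{remark}

A compact metrizable space of dimension at most $d$ is an inverse limit of finite complexes of dimension at most $d$. Cohomology and $K$-theory turn inverse limits into direct limits. In particular, the Atiyah--Hirzebruch spectral sequence is available for such spaces. The next statement is a standard consequence of Bott periodicity.

\begin{prop}\label{positive}
Let $\Omega$ be compact and metrizable of dimension at most $d$. If all primes $p\le d/2$ are invertible in $\Lambda$, then $K^i(\Omega)\otimes\Lambda\cong\bigoplus_{k}H^{2k+i}(\Omega)\otimes\Lambda$ for $i=0,1$.
\end{prop}
\begin{proof}
Put $n=\lfloor d/2\rfloor$. The rank splits off $H^0$. The Newton polynomials $s_1,\dots,s_n$ in the Chern classes are additive on $K^0$. The Chern classes $c_1,\dots,c_{n+1}$ are additive on suspensions, hence on $K^1$. These natural homomorphisms are represented by maps
$$BU\to\prod_{k=1}^nK(\ZZ,2k),\qquad U\to\prod_{k=1}^{n+1}K(\ZZ,2k-1),$$
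which multiply $\pi_{2k}$ by $\pm k!$ and $\pi_{2k-1}$ by $\pm(k-1)!$. After tensoring with $\Lambda$, both maps are bijective on $\pi_j$ for $j\le d$ and surjective for $j=d+1$. So they give natural isomorphisms on finite complexes of dimension at most $d$. Now pass to the limit.
\end{proof}

For a map $f:A\to W$ we write $H_j(f)$ and $H^j(f)$ for the groups of the mapping cylinder relative to $A$. Thus $H^j(f)=0$ for all $j\le d$ means that $f^*$ is bijective in degrees below $d$ and injective in degree $d$.

\section{The complex of admissible patterns}

This section associates a finite cubical complex to a simplicial complex and calculates its homology.

\medskip

Let $L$ be a finite simplicial complex. A labelling of a box in $\ZZ^d$, or of all of $\ZZ^d$, by vertices of $L$ is {\it admissible} if the labels on each unit cube span a simplex of $L$. Repeated labels are allowed.

\begin{definition}
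The complex $B_L$ has one cell $[0,1]^I$ for each $I\subset\{1,\dots,d\}$ and each labelling of $\{0,1\}^I$ whose labels span a simplex of $L$. Faces are attached by restricting labellings. The $d$-cells are called {\rm tiles}.
\end{definition}

Forgetting the labels gives $\pi:B_L\to\TT^d$. Multilinear interpolation of the labels gives a map $B_L\to L$. Together they define
$$f_L:B_L\to L\times\TT^d .$$
All tiles carry the orientation of $\RR^d$. The group $H_d(B_L)$ is a direct summand of the free abelian group $C_d(B_L)$ on the tiles, and $\pi_*:H_d(B_L)\to\ZZ$ is the sum of the coefficients.

Let $t$ be a tile and $a$ a vertex that spans a simplex together with the labels of $t$. Let $\xi_{t,a}$ be the labelling equal to $t$ on $\{0,1\}^d$ and to $a$ elsewhere. It is admissible, and we call it a {\it bubble} with background $a$. If $[a]$ denotes the tile with all labels equal to $a$, the {\it chain of the bubble} is
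$$\beta_{t,a}=\sum_Q\big(\xi_{t,a}|_Q-[a]\big)\in C_d(B_L).$$
Here $Q$ runs through the unit cubes, of which only finitely many contribute.

\begin{lemma}\label{homology}
We have $H_j(f_L)=0$ for $j\le d$. The kernel of $(f_L)_*$ on $H_d(B_L)$ is generated by the chains of the bubbles. More precisely, if a vertex $a_\Delta$ is chosen in each simplex $\Delta$ of positive dimension, it is generated by the $\beta_{t,a_\Delta}$ with $t$ labelled in $\Delta$.
\end{lemma}
\begin{proof}
First let $L=\Delta$ be a simplex with a chosen vertex $a$. Let $V$ be the free abelian group on its vertices. The chains of direction $I$ form the group $V^{\otimes\{0,1\}^I}$. Passing to a face applies the augmentation $V\to\ZZ$ to the factors that are dropped.

In $V$ we use the basis consisting of $a$ and the differences $b-a$, $b\ne a$. A basic tensor is then given, up to translation, by a face $Q$ of the cubical grid, a set $F$ of vertices of $Q$, and labels $b_v\ne a$ for $v\in F$. The augmentation kills $b-a$. So the chain complex splits into summands indexed by the translation classes of the labelled sets $F$.

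The summand for $F=\emptyset$ is the chain complex of $\TT^d$. For $F\neq\emptyset$ we get the chains of $\RR^d$ modulo the faces not containing $F$. This complex calculates the local homology of $\RR^d$ at an interior point of the smallest face containing $F$. Its homology is therefore $\ZZ$, in degree $d$, generated by the sum $\gamma_F$ over all unit cubes containing $F$. Hence $(f_\Delta)_*$ is bijective below degree $d$ and onto in degree $d$, with kernel generated by the $\gamma_F$.

If $F$ is the labelled set where $t$ differs from $a$, then expanding $b=a+(b-a)$ gives
$$\beta_{t,a}=\sum_{\emptyset\ne F'\subset F}\gamma_{F'} .$$
This relation is triangular, so the $\beta_{t,a}$ generate the same group.

For general $L$ we use induction on the number of simplices. If $L$ is not a simplex, write $L=L'\cup\Delta$ with $\Delta$ maximal and $L'\cap\Delta=\partial\Delta$. Then $B_L=B_{L'}\cup B_\Delta$ and $B_{L'}\cap B_\Delta=B_{\partial\Delta}$. In the Mayer--Vietoris sequence
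$$H_j(f_{L'})\oplus H_j(f_\Delta)\to H_j(f_L)\to H_{j-1}(f_{\partial\Delta})$$
the last group vanishes for $j\le d+1$. For $j\le d$ this gives the first assertion. For $j=d+1$ it gives the others, since the kernel in question is the image of $H_{d+1}(f_L)$.
\end{proof}

\section{Substitutions with prescribed cohomology}

We now construct the Delone dynamical systems. The description of a hull as an inverse limit is due to Anderson and Putnam \cite{AP}, and property \eqref{border} below is a form of Kellendonk's border forcing \cite{Ke}. The use of expanding maps of branched manifolds to produce attractors with unexpected topology goes back to Farrell and Jones \cite{FJ}.

\medskip

Let $d\ge2$ and let $Y$ be a finite connected simplicial complex with $\dim Y\le d$. Fix a vertex $y_0$. Let $L$ be $Y$ with one extra edge joining $y_0$ to a new vertex $*$, and let $\kappa:L\to Y$ collapse this edge. Put $B=B_L$ and
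$$f=(\kappa\times{\rm id})\circ f_L=(g,\pi):B\to Y\times\TT^d .$$
Let $\CalB$ be the finite set of bubbles with background in $Y$. Every tile occurs in one of them. By Lemma \ref{homology} their chains generate
$$S_0=\ker\big(f_*:H_d(B)\to H_d(Y\times\TT^d)\big).$$
Let $S\supset S_0$ be the preimage under $f_*$ of the torsion subgroup of $H_d(Y\times\TT^d)$. It is a direct summand of $H_d(B)$ and hence of $C_d(B)$. Its elements have coefficient sum zero.

Let $N$ be a large integer that annihilates the torsion of $H_*(Y)$. All constants below are independent of $N$. Edge paths may repeat vertices, and we fix $l$ such that any two vertices of $Y$ are joined by an edge path with $l$ vertices. The {\it depth} of a lattice point in a cube is its distance from the boundary in the maximum norm.

To each tile $e$ we associate a {\it supertile}, which is a labelling of $\{0,\dots,N\}^d$. It is made in four steps.

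\begin{itemize}
\item[(1)] A point $z$ of depth at most $2$ gets the label $\kappa(e(\lfloor z/N+\frac12\rfloor))$, with rounding in each coordinate. Choose an edge path $a_1,\dots,a_l$ in $Y$ from $\kappa(e(0))$ to $y_0$. Points of depth $2+i$ get the label $a_i$, and deeper points get $y_0$.
\item[(2)] Well inside the region labelled $y_0$ choose separated cubes of side at least $cN$, one for each vertex $a$ of $Y$. Relabel the cube of $a$ according to depth, following an edge path from $y_0$ to $a$. Its core, labelled $a$, is the {\it island} of $a$. This step does not depend on $e$.
\item[(3)] Number the tiles by distinct integers $k(e)\ge2$, independent of $N$. Fix a place $z_0$, the same for all $e$, well inside the region labelled $y_0$ and away from the cubes of (2). Label $z_0+\{0,\dots,k(e)\}^d$ by $*$. This is the {\it marker}.
\item[(4)] For each $\beta\in\CalB$ insert $n_\beta(e)\ge1$ copies of $\beta$ into the island of its background. The copies keep distance at least $5$ from each other and from the boundary of the island.
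\end{itemize}

The numbers $n_\beta(e)$ will be chosen in Lemma \ref{kill}. All these labellings are admissible, and by (1) the supertiles of adjacent tiles agree on their common face. We obtain a substitution $\sigma$ with expansion $N$ on the set $\CalX$ of admissible labellings of $\ZZ^d$. It induces a cellular map $\sigma:B\to B$ with $\pi\sigma=N\pi$. For every box $Q$ with integer corners, possibly of lower dimension, step (1) also shows:
\begin{equation}\label{border}
\xi|_Q\ \mbox{ determines }\ \sigma\xi\ \mbox{ on }\ NQ+[-2,2]^d .
\end{equation}
We write $\sigma_0$ for the substitution obtained by leaving out step (4).

\begin{lemma}\label{homotopy}
Both $f\sigma$ and $f\sigma_0$ are homotopic to $({\rm id}\times N)f$.
\end{lemma}
\begin{proof}
We have to show that $g\sigma\simeq g\sigma_0\simeq g$. Each bubble is removed by a linear homotopy inside one simplex, which gives $g\sigma\simeq g\sigma_0$. On the cube of points of depth at least $3$ in a supertile, $g\sigma_0$ factors through the tree formed by abstract copies of the paths in (1) and (2). The boundary of this cube goes to the end of the tree corresponding to $a_1$. So on this cube we may deform $g\sigma_0$, relative to the boundary, to the constant $a_1$. The resulting map sends each cell of $B$ into the image under $\kappa$ of the simplex spanned by its labels. The same is true of $g$, and the two maps are linearly homotopic.
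\end{proof}

The bubbles make the substitution primitive. In suitable numbers they also remove all unwanted homology of $B$.

\begin{lemma}\label{kill}
For large $N$ the numbers $n_\beta(e)$ can be chosen such that $\sigma_*S=0$.
\end{lemma}
\begin{proof}
On the summand $H_{d-j}(Y)\otimes H_j(\TT^d)$ of $H_d(Y\times\TT^d)$ the map ${\rm id}\times N$ acts as $N^j$. The summand with $j=0$ is free, as $\dim Y\le d$. Hence ${\rm id}\times N$ kills the torsion, and Lemma \ref{homotopy} gives $\sigma_{0*}S\subset S_0$.

We identify bubbles with their chains in the notation. Fix a projection $P:C_d(B)\to S$. Since $S_0$ is free, we can also fix homomorphisms $\lambda_\beta:S_0\to\ZZ$ with $s=\sum_{\beta\in\CalB}\lambda_\beta(s)\beta$ for all $s\in S_0$. These choices do not involve $N$.

The chain $\sigma_{0*}e$ is the sum of the tiles in the supertile of $e$ before step (4). Two such supertiles differ at $O(N^{d-1})$ points. As $Pe$ has coefficient sum zero, the coefficients of $\sigma_{0*}Pe$ are $O(N^{d-1})$. Thus there is an integer $n=O(N^{d-1})$ for which all the numbers
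$$n_\beta(e)=n-\lambda_\beta(\sigma_{0*}Pe)$$
are positive. They are $O(N^{d-1})$, whereas each island has room for $c'N^d$ bubbles. So step (4) can be carried out. It yields
$$\sigma_*e=\sigma_{0*}e-\sigma_{0*}Pe+n\sum_{\beta\in\CalB}\beta .$$
For $s\in S$ we have $Ps=s$ and the coefficients of $s$ add up to zero. Therefore $\sigma_*s=0$.
\end{proof}

Let $\sS_N=\varprojlim(\TT^d,N)$ be the solenoid. It is the suspension of the odometer $\varprojlim\ZZ^d/N^n\ZZ^d$. We have $H^j(\sS_N)=\ZZ[1/N]^{\binom dj}$ for $j\ge1$, and the $K$-groups of $\sS_N$ are the sums of its even and of its odd cohomology groups.

\begin{theorem}\label{realize}
Let $Y$ be a finite connected complex of dimension at most $d$. For every sufficiently large $N$ annihilating the torsion of $H_*(Y)$ there is a primitive substitution with expansion $N$ whose hull $\Omega_Y$ has the following properties.

{\rm (a)} $\Omega_Y$ is an aperiodic, minimal, uniquely ergodic DDSF. It is the suspension of a free minimal $\ZZ^d$-subshift $X_Y$ and has a factor map onto $\sS_N$.

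{\rm (b)} There is a map $\Omega_Y\to Y$ which, together with this factor map, induces isomorphisms $H^j(Y\times\sS_N)\to H^j(\Omega_Y)$ for all $j\le d$.
\end{theorem}
\begin{proof}
Up to homotopy $Y$ is a simplicial complex of the same dimension. We take $\sigma$ from Lemma \ref{kill}. It is primitive since every supertile contains every tile.

(a) Define $\hat\sigma:\Omega(\CalX)\to\Omega(\CalX)$ by $[\xi,x]\mapsto[\sigma\xi,Nx]$. In $\sigma\xi$ a block of $3^d$ labels $*$ occurs only inside markers. The positions of the markers determine the grid of supertiles, and their sizes determine $\xi$. So $\hat\sigma$ is injective and restricts to a homeomorphism of
$$\Omega_Y=\bigcap_n\hat\sigma^n\Omega(\CalX).$$
This set is compact, nonempty and translation invariant, hence the suspension of a subshift $X_Y$. Remark \ref{encode} makes it a DDSF. The positions of the grids of $\hat\sigma^{-n}w$, $n\ge0$, define a factor map to $\sS_N$. Since $\RR^d$ acts freely on $\sS_N$, it acts freely on $\Omega_Y$.

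By \eqref{border}, the tile of $\xi$ at a unit cube $Q$ determines $\sigma^n\xi$ on the $2N^{n-1}$-neighbourhood of $N^nQ$. Thus each pattern of $X_Y$ of side at most $N^{n-1}$ is produced by a single tile $n$ levels higher. That tile occurs in every supertile. Hence the pattern occurs in every cube of side $CN^{n+1}$ of every element of $X_Y$. So the system is linearly repetitive, and therefore minimal and uniquely ergodic, see \cite{LP} and \cite[Section 1]{LS1}.

(b) Let $q:\Omega_Y\to B$ record the position of the origin and the labels on the smallest face containing it. Then $q$ is onto and $q\hat\sigma=\sigma q$. The map $w\mapsto(q\hat\sigma^{-n}w)_{n\ge0}$ from $\Omega_Y$ to $\varprojlim(B,\sigma)$ is onto by compactness and injective by \eqref{border}. So $H^j(\Omega_Y)=\varinjlim(H^j(B),\sigma^*)$.

We use the map $gq:\Omega_Y\to Y$. By Lemma \ref{homotopy}, the homomorphism in (b) is the direct limit of the maps $f^*$. For $j<d$ these are isomorphisms by Lemma \ref{homology}. For $j=d$ the same lemma and the universal coefficient theorem give an exact sequence
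$$0\to H^d(Y\times\TT^d)\stackrel{f^*}{\longrightarrow}H^d(B)\to{\rm Hom}(S,\ZZ)\to0 .$$
By Lemma \ref{kill}, $\sigma^*$ acts as zero on the last group, which therefore disappears in the limit.
\end{proof}

\begin{coro}\label{finite}
If the reduced cohomology $\widetilde H^*(Y)$ is finite, then
$$H^*(\Omega_Y)=H^*(\sS_N)\oplus\widetilde H^*(Y),\qquad K^*(\Omega_Y)=K^*(\sS_N)\oplus\widetilde K^*(Y).$$
The first summands are induced by the factor map, and the second summands are the torsion subgroups.
\end{coro}
\begin{proof}
The reduced groups of $\sS_N$ are $\ZZ[1/N]$-modules, while those of $Y$ are killed by a power of $N$. By the K\"unneth formula the right hand sides are thus the groups of $Y\times\sS_N$. In particular $H^j(Y\times\sS_N)=0$ for $j>d$. So the map of Theorem \ref{realize} is an isomorphism on cohomology in all degrees. By the Atiyah--Hirzebruch spectral sequence it is one on $K$-theory as well.
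\end{proof}

\section{The $K$-theory of tight binding operators}

It remains to choose $Y$. In this section we do so and read off the consequences for $\CalA(\Omega_Y)=C(X_Y)\rtimes\ZZ^d$.

\medskip

For a prime $p$ let $Y_p$ be the $2p$-skeleton of the standard infinite lens space with fundamental group $\ZZ/p$. Thus $Y_2=\RR P^4$. The group $\widetilde H^j(Y_p)$ is $\ZZ/p$ for $j=2,4,\dots,2p$ and zero otherwise. By \cite{Kam},
$$K^0(Y_p)=\ZZ[x]/\big((1+x)^p-1,\ x^{p+1}\big),\qquad K^1(Y_p)=0 .$$
The group $\widetilde K^0(Y_p)$ has order $p^p$. Modulo $p$ the first relation reads $x^p=0$, so $\widetilde K^0(Y_p)\otimes\ZZ/p$ has order $p^{p-1}$. Consequently
\begin{equation}\label{lens}
\widetilde K^0(Y_p)\cong\ZZ/p^2\oplus(\ZZ/p)^{p-2}.
\end{equation}

\begin{theorem}\label{main}
For $d\ge1$ and a subring $\Lambda\subset\QQ$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] Every action of $\ZZ^d$ on the Cantor set satisfies HK over $\Lambda$.
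\item[{\rm (ii)}] Every free, minimal, uniquely ergodic $\ZZ^d$-subshift generated by a primitive substitution satisfies HK over $\Lambda$.
\item[{\rm (iii)}] Every prime $p\le d/2$ is invertible in $\Lambda$.
\end{itemize}
In particular, the HK conjecture for free minimal $\ZZ^d$-actions is true for $d\le3$ and false for every $d\ge4$.
\end{theorem}
\begin{proof}
Proposition \ref{positive} and \eqref{duality} show that (iii) implies (i), and (i) contains (ii). Suppose that a prime $p\le d/2$ is not invertible in $\Lambda$, and take $Y=Y_p$. By Corollary \ref{finite}, \eqref{duality} and \eqref{lens}, the group $K_d(\CalA(\Omega_Y))\otimes\Lambda$ has an element of order $p^2$. The torsion of $H_*(X_Y\rtimes\ZZ^d)\otimes\Lambda$ is killed by $p$. So (ii) fails.
\end{proof}

\begin{remark}{\rm
For $d=4$, $Y=\RR P^4$ and large even $N$, put $R=\ZZ[1/N]$. Then
$$H_0=R\oplus\ZZ/2,\quad H_1=R^4,\quad H_2=R^6\oplus\ZZ/2,\quad H_3=R^4,\quad H_4=\ZZ,$$
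whereas $K_0=\ZZ\oplus R^7\oplus\ZZ/4$ and $K_1=R^8$.}
\end{remark}

In this example $K_0$ is still an iterated extension of the even homology groups. This weaker property survives for two more dimensions.

\begin{theorem}\label{degenerate}
For $d\le5$ the Atiyah--Hirzebruch spectral sequence of the suspension of every Cantor $\ZZ^d$-system degenerates. For every $d\ge6$ there is a system as in Theorem \ref{realize} for which it does not. The torsion of its homology has order $16$ and that of its $K$-theory has order $4$.
\end{theorem}
\begin{proof}
The differentials raise degrees by at least three. Classes of degree at most two are pulled back from a finite set, a circle or a complex projective space, so all differentials vanish on them. This settles $d\le5$.

For $d\ge6$ take $Y=\RR P^4\wedge\RR P^2$. Since $\RR P^2$ is the cone of the degree two map of the circle, the reduced groups of $Y$ are built from the kernel and the cokernel of multiplication by $2$ on those of $\RR P^4$. Hence $\widetilde H^*(Y)$ has order $16$ and $\widetilde K^*(Y)$ has order $4$. So the spectral sequence of $Y$ has a nonzero differential. By Corollary \ref{finite} and naturality, so has that of $\Omega_Y$.
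\end{proof}

Next we bring in the trace. Let $\CalD_N$ be the crossed product of the odometer.

\begin{lemma}\label{classify}
Let $\widetilde H^*(Y)$ be finite. For fixed $d$ and $N$, the algebra $\CalA(\Omega_Y)$ with its trace $\tau$ is determined up to isomorphism by the graded group $\widetilde K^*(Y)$. If this group vanishes, then $\CalA(\Omega_Y)\cong\CalD_N$.
\end{lemma}
\begin{proof}
The crossed product of a free minimal Cantor $\ZZ^d$-system is simple, separable and unital, satisfies the UCT and has finite nuclear dimension \cite{Sz}. Such infinite dimensional algebras are classified by $K_0$, $K_1$, the class of the unit, the tracial states and their pairing with $K_0$, see \cite{EGLN,TWW}. By freeness and unique ergodicity, $\tau$ is the only tracial state of $\CalA(\Omega_Y)$. It restricts to the only tracial state of the unital subalgebra $\CalD_N$. By Corollary \ref{finite},
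$$K_i(\CalA(\Omega_Y))=K_i(\CalD_N)\oplus\widetilde K^{d-i}(Y).$$
The unit lies in the first summand, and $\tau$ vanishes on the second one since it is finite. So the whole invariant is determined as claimed.
\end{proof}

\begin{theorem}\label{hear}
Let $d\ge4$. There are systems $\Omega,\Omega',\Omega''$ as in Theorem \ref{realize} such that:

{\rm (a)} $H^j(\Omega)\cong H^j(\Omega')$ for all $j$, but $K_d(\CalA(\Omega))\not\cong K_d(\CalA(\Omega'))$.

{\rm (b)} There is a trace preserving isomorphism $\CalA(\Omega)\to\CalA(\Omega'')$, but $H^*(\Omega)$ and $H^*(\Omega'')$ are not isomorphic, even as ungraded groups. Selfadjoint operators corresponding to each other have the same spectrum and the same integrated density of states.

Moreover, for all sufficiently large $d$ there is such a system which has torsion in its cohomology and whose tight binding algebra is isomorphic to $\CalD_N$.
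\end{theorem}
\begin{proof}
Write $P^j(k)=S^{j-1}\cup_ke^j$. We use the three complexes
$$\RR P^4,\qquad P^2(2)\vee P^4(2),\qquad P^2(4)$$
with a common $N$. The first two have cohomology $\ZZ/2$ in degrees $2$ and $4$, and the third has $\ZZ/4$ in degree $2$. Their groups $\widetilde K^0$ are $\ZZ/4$, $(\ZZ/2)^2$ and $\ZZ/4$, and their groups $K^1$ vanish. Now (a) and (b) follow from Corollary \ref{finite}, Lemma \ref{classify} and the two facts from \cite{LS1} recalled in Section 1.

By Adams \cite[Theorem 1.7]{A} there is, for some $j$, a map $P^{j+4}(3)\to P^j(3)$ inducing an isomorphism in $K$-theory. Its mapping cone has trivial reduced $K$-theory and reduced cohomology of order $9$. This gives the last assertion.
\end{proof}

\section{Fundamental groups of aspherical manifolds}

The substitution made use of the dilations of $\ZZ^d$. In this section we show that admissible labellings disprove the conjecture without them. We no longer obtain subshifts or unique ergodicity.

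\medskip

Let $M$ be a closed smooth aspherical manifold of dimension $d\ge1$. Its fundamental group $\Gamma$ is infinite and torsion-free. We assume that $\Gamma$ is exact, which means that it has an amenable action on the Cantor set (see \cite{RS}). Amenable, linear and hyperbolic groups are exact. Fix a prime $p$.

\begin{lemma}\label{base}
There is a free, minimal, amenable Cantor $\Gamma$-space $Z$ with $H^j(\Omega(Z);\FF)=0$ for all $j\ge1$ and $\FF\in\{\FF_2,\FF_p\}$.
\end{lemma}
\begin{proof}
Let $Z_1$ be a minimal subset of the product of an amenable Cantor action with a free one; the latter exists by \cite{HM}. Both properties pass to extensions.

Triangulate $M$, and suppose that $Z_n$ is given. A class in $H^j(\Gamma;C(Z_n,\FF))$ is represented by a continuous equivariant map $z\mapsto u_z$ into the simplicial $j$-cocycles of $\widetilde M$ with values in $\FF$. For $j\ge1$ consider
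$$\{(z,c)\in Z_n\times C^{j-1}(\widetilde M;\FF):\delta c=u_z\}.$$
As $\FF$ is finite, this $\Gamma$-space is compact, metrizable and totally disconnected. It is nonempty since $\widetilde M$ is contractible. The given class vanishes on it, and hence on a minimal subset $Z_{n+1}$. There are countably many classes at each stage, so we can arrange that each of them is treated at some later stage. Then $Z=\varprojlim Z_n$ has the required properties.
\end{proof}

Let $Y$ be a finite connected simplicial complex. Give $\Gamma$ a left invariant word metric, and let $E_r$ be the ball of radius $r$ around the identity. Let $\CalX_r$ be the set of labellings of $\Gamma$ by vertices of $Y$ such that the labels on every set of diameter at most $r$ span a simplex. The action is $(\gamma\xi)(h)=\xi(\gamma^{-1}h)$. The set $\CalX_\infty=\bigcap_r\CalX_r$ is the union of the full shifts over the simplices of $Y$.

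Choose $\theta\in C_c(\widetilde M)$ with $\theta\ge0$ and $\sum_h\theta(h^{-1}x)=1$. The sets $F_x=\{h:\theta(h^{-1}x)>0\}$ have diameter at most some $r_0\ge1$. For $r_0\le r\le\infty$ we thus get a map
$$g:\Omega(\CalX_r\times Z)\to Y,\qquad g[\xi,z,x]=\sum_h\theta(h^{-1}x)\,\xi(h).$$

\begin{lemma}\label{fullshift}
For $r=\infty$ we have $H^j(g;\FF_p)=0$ for $j\le d$.
\end{lemma}
\begin{proof}
We prove this for all finite complexes, connected or not. First let $Y$ be a simplex with a chosen vertex $a$. For a finite set $F\subset\Gamma$ with labels different from $a$, consider the characteristic function of the corresponding cylinder set. These functions form a basis of $C(\CalX_\infty,\FF_p)$. As $\Gamma$ is torsion-free, it permutes those with $F\neq\emptyset$ freely. Hence $C(\CalX_\infty\times Z,\FF_p)$ is the sum of $C(Z,\FF_p)$ and a free $\FF_p\Gamma$-module. By Poincar\'e duality a free module has no cohomology below degree $d$. Together with Lemma \ref{base} and minimality of $Z$ this proves the claim for a simplex.

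In general write $Y=Y'\cup\Delta$ as in Lemma \ref{homology}, and indicate the complex by a subscript. The claim follows by induction from the Mayer--Vietoris sequence
$$H^{j-1}(g_{\partial\Delta};\FF_p)\to H^j(g_Y;\FF_p)\to H^j(g_{Y'};\FF_p)\oplus H^j(g_\Delta;\FF_p).\eqno\qedhere$$
\end{proof}

The following lemma takes the place of the substitution.

\begin{lemma}\label{insert}
Let $r_0\le r<\infty$ and let $U\subset\CalX_r\times Z$ be clopen. There are a finite $r'\ge r$ and a continuous equivariant map $\sigma:\CalX_{r'}\times Z\to\CalX_r\times Z$ over $Z$ such that $g\sigma\simeq g$ on the suspension, and $\sigma^{-1}(U)$ is either empty or meets every orbit.
\end{lemma}
\begin{proof}
If $U$ misses $\CalX_\infty\times Z$, it misses $\CalX_{r'}\times Z$ for large $r'$ and we take the inclusion. Otherwise $U$ contains a set $\{\xi:\xi|_{E_k}=w\}\times U'$, where the labels of $w$ lie in a simplex $\Delta$ and $U'\subset Z$ is clopen and nonempty.

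For each vertex $a$ choose an edge path $a_1,\dots,a_l$ from a vertex of $\Delta$ to $a$, with $l$ independent of $a$. Put $R=k+lr$. Extend $w$ to a labelling $w_a$ of $E_R$ by using the label $a_i$ on $E_{k+ir}\setminus E_{k+(i-1)r}$. A set of diameter at most $r$ meets at most two consecutive zones, so its labels span a simplex.

Call $\gamma$ a {\it centre} for $z$ if $\gamma^{-1}z\in U'$. By freeness we can shrink $U'$ so that distinct centres are more than $2R+r$ apart. Put $r'=2(R+r)$. Define $\sigma(\xi,z)$ by replacing $\xi$ on $\gamma E_R$ with the translate of $w_{\xi(\gamma)}$, for each centre $\gamma$. The outermost zone then has the label $\xi(\gamma)$, and the labels of $\xi$ on $\gamma E_{R+r}$ span a simplex. So the new labelling is in $\CalX_r$. We have $\sigma(\CalX_{r'}\times U')\subset U$. Since $Z$ is minimal, every orbit meets $\sigma^{-1}(U)$.

Let $\sigma'$ be defined in the same way, but with the constant label $\xi(\gamma)$ on $\gamma E_R$. Then $g\sigma'$ and $g$ are linearly homotopic. The maps $g\sigma$ and $g\sigma'$ differ only at those $x$ for which $F_x$ meets some $\gamma E_{R-r}$, and then $F_x\subset\gamma E_R$. There $g\sigma$ factors through the contractible complex formed by $\Delta$ and an abstract copy of the path. On the boundary of this region it takes the end of the path as its value. Contracting the complex to this end deforms $g\sigma$ to $g\sigma'$. The deformation near $\gamma$ is a translate of one depending only on $\xi(\gamma)$, so it is continuous and equivariant.
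\end{proof}

\begin{prop}\label{extension}
There are a minimal Cantor extension $X$ of $Z$ and a map $g:\Omega(X)\to Y$ with $H^j(g;\FF_p)=0$ for $j\le d$.
\end{prop}
\begin{proof}
We build an inverse sequence of spaces $X_n=\CalX_{r_n}\times Z$. Its bonding maps are equivariant, lie over $Z$ and commute with $g$ up to homotopy. They are of two kinds.

Given a clopen subset of $X_n$, we may apply Lemma \ref{insert} to it. Given $u\in H^j(\Omega(X_n);\FF_p)$ with $j<d$, Lemma \ref{fullshift} shows that the restriction of $u$ to $\Omega(\CalX_\infty\times Z)$ is in the range of $g^*$. By continuity the same holds on $\Omega(\CalX_r\times Z)$ for some finite $r\ge r_n$, and we may take the inclusion as the next map.

At each stage there are countably many clopen sets and classes. We arrange that the pullback of each of them is treated at some later stage, and put $X=\varprojlim X_n$. Every nonempty clopen subset of $X$ meets every orbit, so $X$ is minimal. Being infinite, it is a Cantor set.

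Let $g:\Omega(X)\to Y$ be the map coming from $X_1$. By construction $g^*$ is onto in degrees below $d$. In degrees up to $d$ it is injective at every stage, because $X_n\supset\CalX_\infty\times Z$. So it is injective in the limit.
\end{proof}

\begin{theorem}\label{general}
Let $M$ be a closed smooth aspherical manifold of dimension $d$ with exact fundamental group $\Gamma$.

{\rm (a)} For each prime $p\le d/2$ there is a free, minimal, amenable Cantor $\Gamma$-space $X$ such that $K_d(C(X)\rtimes_r\Gamma)$ has an element of order $p^2$ and $H_*(X\rtimes\Gamma)$ has none.

{\rm (b)} If $M$ is orientable, then all free, minimal, amenable Cantor actions of $\Gamma$ satisfy HK if and only if $d\le3$.
\end{theorem}
\begin{proof}
(a) Take $X$ and $g$ from Proposition \ref{extension} with $Y=Y_p$, and put $\Omega=\Omega(X)$. The Stiefel--Whitney classes $w_1,w_2$ of $TM$ vanish on $\Omega(Z)$ by Lemma \ref{base}, so \eqref{duality} applies. By induction on $k$ we have $H^j(g;\ZZ/p^k)=0$ for $j\le d$.

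Let $u\in H^j(\Omega)$, $1\le j\le d$, satisfy $p^2u=0$. Then $u$ is the Bockstein of a class in $H^{j-1}(\Omega;\ZZ/p^2)$. This class comes from $Y_p$, hence so does $u$, and $pu=0$. As $H^0(\Omega)=\ZZ$, the homology of $X\rtimes\Gamma$ has no element of order $p^2$.

Now consider the Atiyah--Hirzebruch spectral sequence with coefficients $\ZZ/p^2$. The relative group $K^0(g;\ZZ/p^2)$ lies in filtration $d+1$. As $\dim Y_p\le d$, it maps to zero in $K^0(Y_p;\ZZ/p^2)$. So $g^*$ is injective on the latter group. Since $p^2$ kills $\widetilde K^0(Y_p)$, this group embeds in $K^0(Y_p;\ZZ/p^2)$. It follows that $g^*:\widetilde K^0(Y_p)\to K^0(\Omega)$ is injective, and \eqref{lens} provides the required element.

(b) For $d\ge4$ use (a) with $p=2$. Orientable manifolds of dimension at most three are spin, so for $d\le3$ the claim follows from \eqref{duality} and Proposition \ref{positive}.
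\end{proof}

A torsion-free virtually polycyclic group is amenable. It is the fundamental group of an infra-solvmanifold whose dimension is its Hirsch length \cite{B}. We conclude:

\begin{coro}
Every torsion-free virtually polycyclic group of Hirsch length at least four has a free minimal action on the Cantor set that violates the HK conjecture.
\end{coro}

\end{document}
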